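\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{definition}[lem]{Definition}
\numberwithin{equation}{section}
\parskip=\medskipamount

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\af}{\mathfrak a}
\newcommand{\gf}{\mathfrak g}
\newcommand{\hf}{\mathfrak h}
\newcommand{\kf}{\mathfrak k}
\newcommand{\lf}{\mathfrak l}
\newcommand{\mf}{\mathfrak m}
\newcommand{\nf}{\mathfrak n}
\newcommand{\pf}{\mathfrak p}
\newcommand{\tf}{\mathfrak t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bs}{\backslash}
\newcommand{\ve}{\varepsilon}
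\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Unitary cohomology and the $\ell^2$-spectrum of non-uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\ell^2$-Laplacian of an arbitrary lattice in a semisimple
Lie group is invertible in every degree below the Borel--Wallach range, and
that this bound is sharp. For $\SL(n,\Z)$, zero lies in the spectrum exactly
in the degrees from $\lfloor n^2/4\rfloor$ to $n(n-1)/2$. The main step
relates the cohomology of a lattice, with coefficients in any unitary
representation, to parabolically induced representations with positive
parameter.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The $L^2$-invariants of cocompact lattices in semisimple Lie groups have been
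computed in \cite{Bo2}, \cite{LM}, \cite{Ol}. For non-uniform lattices the
$L^2$-Betti numbers are known as well \cite{CG}, \cite{Ga}, but the rest of the
spectrum near zero is much less understood. Hyperbolic manifolds of finite
volume were studied in \cite{LL} and \cite{LuS}. Kammeyer \cite{Ka} took up
the general problem and obtained an upper bound for the middle Novikov--Shubin
invariant in $\Q$-rank one. The first question about the spectrum is in which
degrees it contains zero (cf.\ \cite{Lo}). To our knowledge this has remained
open even for $\SL(n,\Z)$.

Let us fix the definitions. Let $G$ be a connected linear semisimple Lie group
without compact factors, $K$ a maximal compact subgroup with Cartan involution
$\theta$, and $X=G/K$. Put
\[
\delta(G)=\rk_\C G-\rk_\C K,\qquad q_0(G)=\tfrac12\left(\dim X-\delta(G)\right).
\]
Let $(\tau,E)$ be an irreducible finite dimensional complex representation of
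$G$. A torsion free lattice $\Gamma\subset G$ has a finite classifying complex.
Its cellular cochains with coefficients in $\ell^2(\Gamma)\otimes E$ form a
complex of Hilbert spaces. We write $\Delta^{(2)}_q(\Gamma,E)=dd^*+d^*d$ for
the Laplacian in degree $q$, and we omit $E$ if $E=\C$. Whether this operator
is invertible does not depend on the classifying complex, and does not change
on passing to a subgroup of finite index.

If $\Gamma$ is cocompact, the complex is homotopy equivalent to the $L^2$ de
Rham complex of $X$. Then $\Delta_q^{(2)}(\Gamma)$ fails to be invertible
exactly in the Borel--Wallach range $q_0(G)\le q\le q_0(G)+\delta(G)$. If
$\Gamma$ is not cocompact, one has to remove infinitely many horoballs from
$X$, and their boundaries create new spectrum near zero. Our first result says
that none of it occurs below the Borel--Wallach range.

\begin{theo}\label{th-l2}
Let $\Gamma\subset G$ be a torsion free lattice. Then
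$\Delta_q^{(2)}(\Gamma,E)$ is invertible for all $q<q_0(G)$. If
$\tau\cong\tau\circ\theta$, for instance if $E=\C$, it is not invertible for
$q=q_0(G)$.
\end{theo}

In the notation of \cite[Chapter 2]{Lu}, it follows that the Novikov--Shubin
invariants satisfy $\alpha_p(\Gamma)=\infty^+$ for $1\le p\le q_0(G)$.

The strongest earlier result in higher rank that we know of is due to Bader
and Sauer. For irreducible lattices in groups with property (T),
\cite[Theorem D]{BS} implies invertibility for $q<\rk_\R G$. Their proof uses
polynomial filling functions, which are available below the rank. L\'opez
Neumann and Paucar have adapted that method to rank one (see
\cite[\S1.1]{BS}). For $\SL(n,\Z)$, Theorem \ref{th-l2} replaces the range
$q<n-1$ by $q<\lfloor n^2/4\rfloor$. For $E_8(\Z)$ it replaces $q<8$ by $q<64$.
In the case of $\SL(n,\Z)$ we can also treat all the remaining degrees.

\begin{theo}\label{th-sln}
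Let $n\ge2$ and let $\Gamma\subset\SL(n,\Z)$ be a torsion free subgroup of
finite index. Then zero belongs to the spectrum of $\Delta_q^{(2)}(\Gamma)$ if
and only if
\[
\lfloor n^2/4\rfloor\le q\le n(n-1)/2.
\]
\end{theo}

Both theorems come from a statement about arbitrary unitary coefficients. Let
$P=LN$ be a parabolic subgroup of $G$, with $L=MA$. For an irreducible unitary
representation $\sigma$ of $L$ and $\lambda\in\af^*$, let $I(P,\sigma,\lambda)$
be the $(\gf,K)$-module obtained from $\sigma\otimes e^\lambda$ by normalized
induction. We call $\lambda$ \emph{positive} if
$\langle\lambda,\alpha\rangle>0$ for all roots $\alpha$ of $\af$ in $\nf$. The
case $P=G$, $\lambda=0$ is allowed. Weak containment is denoted by $\prec$.

\begin{definition}
Let $\cH_0$ be a unitary representation of $G$. A datum of degree $q$ for
$\cH_0$ is a triple $(P,\sigma,\lambda)$ with $\lambda$ positive such that
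\[
\Ind_P^G\sigma\prec\cH_0\qquad\text{and}\qquad
H^q(\gf,K;I(P,\sigma,\lambda)\otimes E)\neq0.
\]
\end{definition}

\begin{theo}\label{th-main}
Let $\Gamma\subset G$ be a lattice and $V$ a unitary representation of
$\Gamma$. If $H^q(\Gamma,V\otimes E)\ne0$, then the unitarily induced
representation $\Ind_\Gamma^GV$ has a datum of degree $q$.
\end{theo}

Here $H^q$ is ordinary, unreduced, group cohomology. For congruence subgroups
and $V=\C$, statements of this kind follow from the work of Franke \cite{Fr}.
They are used in this way in \cite{LSc} and \cite{LSu}. That theory does not
apply to infinite dimensional $V$. The unipotent subgroups of $\Gamma$ may then
have almost invariant vectors which are not invariant, so a form is no longer
uniformly approximated in the cusps by its constant terms.

\begin{theo}\label{th-van}
Let $\Gamma$ and $V$ be as in Theorem \ref{th-main}. Suppose that
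$\Ind_\Gamma^GV$ is tempered, or that the highest weight of $E$ is regular. Then
$H^q(\Gamma,V\otimes E)=0$ for all $q<q_0(G)$.
\end{theo}

For $V=\C$ and regular $E$ this is the vanishing theorem of Saper \cite{Sa} and
Li--Schwermer \cite{LSc}. Allowing all $V$ makes it uniform. Indeed, let
$\Gamma$ be torsion free and $E$ regular. By Lemma \ref{lem-cstar}, the
$E$-twisted combinatorial Laplacians in degrees $q<q_0(G)$ are bounded below by
one positive constant on all finite covers of the classifying complex.

We now outline the proof of Theorem \ref{th-main}. Following H\"ormander
\cite{Ho}, we solve $d\beta=\alpha$ in an $L^2$-space whose weight is adapted
to the growth of $\alpha$. This requires a lower bound for a Witten Laplacian
\cite{Wit} on $\Gamma\bs X$. By reduction theory the weight can be chosen so
that it resembles a Busemann function at infinity. We are thus led to model
operators, attached to a parabolic subgroup $P$, a positive $\lambda$ and an
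arbitrary unitary representation of $P$.

The difficulty is that $N$ may act non-trivially. Among the models without a
spectral gap we choose one for which $\|\lambda\|$ is minimal. The dilations by
$A$ contract the characters of the successive layers of $N$, so these
characters are unstable in the sense of invariant theory. The Kirwan--Ness
stratification then provides a function which is logarithmically homogeneous
under a smaller parabolic subgroup. Deforming the weight by this function
lowers $\|\lambda\|$. This allows us to conclude that a minimal model can be
found on which $N$ acts trivially.

Our method is qualitative. It does not give the finite values of the
Novikov--Shubin invariants above $q_0(G)$. We determine all degrees in which
zero belongs to the spectrum only for $\SL(n,\Z)$.

Section \ref{sec-prelim} contains notation, and section \ref{sec-exh} the input
from reduction theory. In section \ref{sec-def} we collect three analytic
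lemmas. The model operators are studied in section \ref{sec-model}. Theorem
\ref{th-main} is proved in section \ref{sec-lattice}, Theorems \ref{th-van} and
\ref{th-l2} in section \ref{sec-van}, and Theorem \ref{th-sln} in section
\ref{sec-sln}.

\section{Preliminaries}\label{sec-prelim}

Let $\gf=\kf\oplus\pf$ be the Cartan decomposition. We use the inner product on
$\gf$ given by the Killing form and $\theta$, and identify $\pf$ with $\pf^*$.
Let $o=eK\in X$. We fix an inner product on $E$ for which $\kf$ acts by
skew-adjoint and $\pf$ by self-adjoint operators. Unitary representations are
taken on separable Hilbert spaces.

For a parabolic subgroup $P$ let $P=MAN$ be the Langlands decomposition with
$\theta$-stable Levi subgroup $L=MA$. Let $\rho_P$ be the half sum of the roots
of $\af$ in $\nf$, counted with multiplicity. Define $H_P\colon X\to\af$ by
$H_P(nma\cdot o)=\log a$.

For $Z\in\pf$ let $P_Z$ be the parabolic subgroup whose Lie algebra is the sum
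of the eigenspaces of $\ad Z$ with eigenvalues $\ge0$. Put
\[
b_Z(x)=\langle Z,H_{P_Z}(x)\rangle,\qquad x\in X.
\]
This is a multiple of a Busemann function, and its gradient at $o$ is $Z$. If
$P$ is any parabolic subgroup whose closed positive chamber contains $Z$, then
$b_Z=\langle Z,H_P\rangle$.

The group $G$ acts on $\cF=C^\infty(X)/\R$ by translations. The map
$Z\mapsto b_Z$ is a homeomorphism of $\pf$ onto a closed $G$-invariant subset
$\cB\subset\cF$. The orbit $G\cdot b_Z=K\cdot b_Z$ is isomorphic to $G/P_Z$.

Let $\Gamma$ be a torsion free lattice. There is a square matrix $\Delta_q$
over $\C\Gamma$ which represents the Laplacian on cellular $q$-cochains with
values in $V\otimes E$, for all unitary $V$ at once. The following fact is
standard.

\begin{lem}\label{lem-cstar}
Let $\cA$ be the reduced or the full $C^*$-algebra of $\Gamma$. Then $\Delta_q$
is invertible over $\cA$ if and only if $H^q(\Gamma,V\otimes E)=0$ for all
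representations $V$ of $\cA$.
\end{lem}
\begin{proof}
If $\Delta_q$ is invertible, a cocycle $z$ equals $dd^*\Delta_q^{-1}z$.
Otherwise, some state of the matrix algebra over $\cA$ vanishes on the positive
element $\Delta_q$. The GNS construction gives a representation $V$ of $\cA$
and a non-zero cochain killed by $\Delta_q$. This cochain is a cocycle
orthogonal to all coboundaries.
\end{proof}

\section{An exhaustion function}\label{sec-exh}

Let $\Gamma\subset G$ be a lattice. We use reduction theory in the following
form. There is a $\Gamma$-invariant countable set $\cP$ of mutually conjugate
parabolic subgroups. Their split components are identified with one Euclidean
space $\af_\Gamma$, with simple roots $\alpha_i$ and fundamental weights
$\varpi_i$. For $P\in\cP$ let $Q_i(P)\supset P$ be the parabolic subgroup
defined by $\varpi_i$. The logarithms $H^P\colon X\to\af_\Gamma$ of the split
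components can be normalized by additive constants so that
$H^{\gamma P\gamma^{-1}}(\gamma x)=H^P(x)$ for $\gamma\in\Gamma$, and so that
$\varpi_i\circ H^P$ depends only on $Q_i(P)$.

Say that $P$ \emph{$c$-reduces} $x$ if $\alpha_i(H^P(x))\ge-c$ for all $i$.
Then the following holds.
\begin{enumerate}
\item[(R1)] There is $c_0$ such that every $x$ is $c_0$-reduced by some
$P\in\cP$.
\item[(R2)] For every $c$ there is $C$ such that $Q_i(P)=Q_i(P')$ whenever $P$
and $P'$ both $c$-reduce a point $x$ with $\alpha_i(H^P(x))\ge C$.
\item[(R3)] For every $C$, the set of $x$ with $\|H^P(x)\|\le C$ for some
$P\in\cP$ is relatively compact modulo $\Gamma$.
\end{enumerate}
For arithmetic $\Gamma$, the set $\cP$ consists of the minimal rational
parabolic subgroups, and these are the properties of Siegel sets proved in
\cite[\S\S12, 13, 15]{Bo1}. In real rank one they are proved in \cite{GR}. In
general, modulo the center, $\Gamma$ has finite index in a product of
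irreducible lattices. Each of these is of one of the two types \cite{Ma}, and
one takes products. For cocompact $\Gamma$ we have $\cP=\{G\}$ and
$\af_\Gamma=0$.

\begin{prop}\label{prop-h}
There is a smooth $\Gamma$-invariant function $h\colon X\to[0,\infty)$ with the
following properties.
\begin{enumerate}
\item $h$ is proper on $\Gamma\bs X$, and $dh$ is bounded together with all its
covariant derivatives.
\item If $g_n\to\infty$ in $\Gamma\bs G$, then a subsequence of the functions
$x\mapsto h(g_nx)$ converges in $\cF$ to some $b_Z$ with $\|Z\|=1$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $P$ and $P'$ both $c$-reduce $x$, and put $H=H^P(x)$,
$H'=H^{P'}(x)$. Let $J$ be the set of $j$ for which $\alpha_j(H)$ and
$\alpha_j(H')$ are both less than $C$. By (R2), $\varpi_i(H-H')=0$ for
$i\notin J$. So $H-H'$ lies in the span of the coroots $\alpha_j^\vee$,
$j\in J$. For $j\in J$, the numbers $\alpha_j(H)$ and $\alpha_j(H')$ lie in
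$[-c,C]$. Hence both $H-H'$ and $\langle H-H',H+H'\rangle$ are bounded in terms
of $c$.

Let $h_0(x)$ be the supremum of $\|H^P(x)\|$ over all $P$ which $c_0$-reduce
$x$. This is a $\Gamma$-invariant Borel function, and we have just shown that
\begin{equation}\label{h0}
h_0(x)^2=\|H^P(x)\|^2+O_c(1)\qquad\text{if $P$ $c$-reduces $x$.}
\end{equation}
The maps $H^P$ are uniformly Lipschitz. Therefore the oscillation of $h_0$ on
unit balls is bounded. Let $h$ be the convolution of $h_0$ with a smooth,
compactly supported, bi-$K$-invariant probability density. Together with (R3)
we obtain (1).

Now let $g_n\to\infty$. Choose $P_n$ which $c_0$-reduces $g_no$ and put
$H_n=H^{P_n}(g_no)$. Then $\|H_n\|\to\infty$. For $x$ in a fixed compact set,
$P_n$ $c$-reduces $g_nx$ with $c$ independent of $n$. So \eqref{h0} gives
\[
h_0(g_nx)=\|H_n\|+\left\langle H_n/\|H_n\|,\,H^{P_n}(g_nx)-H_n\right\rangle+o(1),
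\]
locally uniformly in $x$. After passing to a subsequence, $g_n^{-1}P_ng_n$
converges to a parabolic subgroup, and $H_n/\|H_n\|$ converges to a unit vector
$Z$ in its closed positive chamber. Then $h_0(g_nx)-\|H_n\|\to b_Z(x)$ locally
uniformly. Convolution turns this into convergence in $C^\infty(X)$. It changes
$b_Z$ only by a constant, because the transitive group $P_Z$ acts on $b_Z$ by
adding constants. This proves (2).
\end{proof}

\section{Deformed de Rham complexes}\label{sec-def}

Let $(\pi,\cH)$ be a unitary representation of $G$. Put
$C^q=(\cH\otimes\Lambda^q\pf^*\otimes E)^K$, and let $W^q\subset C^q$ be the
subspace of elements whose components are $C^1$-vectors. Let $e_i$ be an
orthonormal basis of $\pf$. Denote by $\ve_i$ and $\iota_i$ exterior and
interior multiplication by $e_i$. On smooth vectors put
\[
d=\sum_i\ve_i\left(\pi(e_i)+\tau(e_i)\right),\qquad
D=d+d^*=\sum_i(\ve_i-\iota_i)\pi(e_i)+\sum_i(\ve_i+\iota_i)\tau(e_i).
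\]
By Kuga's lemma \cite[II.2]{BW}, $D^2=\tau(\Omega)-\pi(\Omega)$, where $\Omega$
is the Casimir element. Hence $D$ is essentially self-adjoint \cite{NS}. The
action of $\kf$ on the components of elements of $C^q$ is bounded. So the same
formula gives
\begin{equation}\label{garding}
\|\pi(\zeta)\omega\|\le C\|\zeta\|\left(\|D\omega\|+\|\omega\|\right),\qquad
\zeta\in\gf.
\end{equation}
Thus the closure of $D$ has domain $\bigoplus_qW^q$.

Let $Y$ be a second countable locally compact $G$-space. A \emph{covariant
representation over $Y$} is a unitary representation $\cH$ of $G$ with a
$G$-equivariant projection valued measure on $Y$. Equivalently, it is a
non-degenerate representation of $C_0(Y)\rtimes G$. Bounded Borel functions on
$Y$ act on $\cH$, and every $\omega\in C^q$ has a spectral measure $m_\omega$ on
$Y$. We say that $\omega$ is \emph{supported} in a Borel set if $m_\omega$ is
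concentrated on it. Covariant representations can be pushed forward along
equivariant maps.

A Borel function $f$ on $Y$ is called \emph{tame} if $g\mapsto f(g^{-1}y)$ is
smooth for all $y$, and all derivatives $\zeta_1\cdots\zeta_kf$ with $k\ge1$,
$\zeta_i\in\gf$, are bounded on $Y$. A bounded tame function preserves smooth
vectors and $C^1$-vectors, and $[\pi(\zeta),f]=\zeta f$.

A \emph{weight} is a bounded, tame, $K$-equivariant map
$\eta=\sum\eta_ie_i\colon Y\to\pf$ such that $e_i\eta_j=e_j\eta_i$. We need two
examples.
\begin{itemize}
\item If $u$ is real, tame and $K$-invariant, then $du=\sum(e_iu)e_i$ is a
weight.
\item If $Y\subset\cF$ is compact and invariant, then
$\varphi\mapsto\nabla\varphi(o)$ is a continuous weight. We call it the
\emph{tautological} weight.
\end{itemize}
For a weight $\eta$ put
\[
d_\eta=d+\sum_i\eta_i\ve_i,\qquad D_\eta=D+\sum_i\eta_i(\ve_i+\iota_i).
\]
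Then $d_\eta^2=0$ and $\|D_\eta-D_{\eta'}\|\le\|\eta-\eta'\|_\infty$. We fix the
degree $q$ and define
\[
\kappa(\cH,\eta)=\inf\left\{\|D_\eta\omega\|\colon\omega\in W^q,\ \|\omega\|=1\right\}.
\]

\begin{lem}\label{lem-bdd}
Let $f$ be real, bounded, tame and $K$-invariant. Then $\kappa(\cH,\eta)>0$ if
and only if $\kappa(\cH,\eta+df)>0$.
\end{lem}
\begin{proof}
The closure of $d_\eta$ defines a Hilbert complex. Its sum with its adjoint is a
self-adjoint extension of the essentially self-adjoint operator $D_\eta$, so it
equals the closure of $D_\eta$. Therefore $\kappa(\cH,\eta)>0$ means that the
complex is exact in degree $q$ and that its differential from degree $q$ to
degree $q+1$ has closed range \cite[\S1.1]{Ho}. Both properties are preserved
by the isomorphism $d_{\eta+df}=e^{-f}d_\eta e^f$.
\end{proof}

The next lemma is a form of IMS localization (see \cite{Si}).

\begin{lem}\label{lem-ims}
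Let $u$ be real, tame and $K$-invariant, and let $R,c>0$. Suppose that
$\|D_\eta\omega\|\ge c\|\omega\|$ whenever $\omega\in W^q$ is supported in one of
the sets $\{|u-t|\le R\}$, $t\in\R$. Then
$\kappa(\cH,\eta)\ge c-2\|du\|_\infty/R$.
\end{lem}
\begin{proof}
Choose a real $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$ and
$\int\chi'^2\le4$. Put $\chi_t=R^{-1/2}\chi((u-t)/R)$. For $\omega\in W^q$ we have
\[
c\|\chi_t\omega\|\le\|D_\eta(\chi_t\omega)\|\le\|\chi_tD_\eta\omega\|+
\big\|\,|d\chi_t|\,\omega\big\|.
\]
Now take the $L^2$-norm with respect to $t$.
\end{proof}

Finally we pass to limits. The use of ultraproducts to produce harmonic vectors
follows \cite{Sh} and \cite{BS}.

\begin{lem}\label{lem-lim}
Let $\eta$ be a continuous weight. Let $\omega_n\in W^q$ be unit vectors such
that $D_\eta\omega_n\to0$ and such that $m_{\omega_n}$ converges weakly to a
probability measure $m$. Then there is a covariant representation $\cH'$, weakly
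contained in $\cH$ as a representation of $C_0(Y)\rtimes G$, and there is
$\omega'\in W^q(\cH')$ with $D_\eta\omega'=0$ and $m_{\omega'}=m$.
\end{lem}
\begin{proof}
Consider the bounded sequences $(v_n)$ in $\cH$ whose spectral measures are
uniformly tight and for which $\sup_n\|\pi(g)v_n-v_n\|\to0$ as $g\to e$. They
form a vector space, stable under $G$ and under bounded continuous functions on
$Y$. Give it the limit of the inner products along a non-principal ultrafilter.
The separated completion carries a covariant representation. An element of
$C_c(G\times Y)$ acts on sequences term by term, since the Riemann sums converge
uniformly in $n$. So its norm is at most its norm on $\cH$.

By \eqref{garding}, the orbit maps of the components of $\omega_n$ are uniformly
Lipschitz. Hence $(\omega_n)$ defines an element $\omega'$ with $m_{\omega'}=m$.
Let $(\pi',\cH')$ be the separable covariant subrepresentation generated by its
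components. These components have Lipschitz orbit maps, so
$\omega'\in W^q(\cH')$.

Let $\phi\in C_c^\infty(G)$. On $C^1$-vectors we have
$\pi(\phi)\pi(e_i)=\pi(\phi_i)$ with $\phi_i\in C_c^\infty(G)$. Thus
$\pi(\phi)D_\eta$ is composed of bounded operators which act term by term. It
follows that $\pi'(\phi)D_\eta\omega'=0$ for all $\phi$, and so
$D_\eta\omega'=0$.
\end{proof}

In particular $\cH'\prec\cH$ as representations of $G$. The projection attached
to a $G$-invariant Borel set commutes with $D_\eta$. So if $m$ is concentrated on
a closed invariant subset, we may take $\cH'$ to be a covariant representation
over that subset.

\section{The model operators}\label{sec-model}

Fix a unitary representation $\cH_0$ of $G$. In this section $\eta$ denotes the
tautological weight, or its pullback to a space over $\cB$.

\begin{prop}\label{prop-model}
Let $\cH\prec\cH_0$ be a covariant representation over a compact invariant
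subset of $\cB$. If $\kappa(\cH,\eta)=0$, then $\cH_0$ has a datum of degree $q$.
\end{prop}

The proof takes up the rest of the section.

\subsection{A minimal parameter}
Call $Z\in\pf$ \emph{exceptional} if there is a covariant representation
$\cH\prec\cH_0$ over the orbit $G\cdot b_Z$ with $\kappa(\cH,\eta)=0$.

Under the hypothesis of the proposition, exceptional elements exist. Indeed, by
Lemma \ref{lem-lim} we may assume that there is $\omega\ne0$ with
$D_\eta\omega=0$. Let $b_Z$ lie in the support of $m_\omega$. Project $\omega$ to
invariant neighborhoods shrinking to $G\cdot b_Z$, normalize, and apply Lemma
\ref{lem-lim} again.

The set of exceptional elements is closed. To see this, let $Z_n\to Z$ with
$Z_n$ exceptional. Apply Lemma \ref{lem-lim} to the direct sum of the
corresponding representations, with $\omega_n$ in the $n$-th summand.

We fix an exceptional $Z$ of minimal norm and write $P=P_Z=LN$. By Mackey's
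imprimitivity theorem, the covariant representations over $G\cdot b_Z=G/P$ are
the representations $\Ind_P^G\cV$, where $\cV$ is a unitary representation of
$P$. We call $\cV$ \emph{critical} if
\[
\Ind_P^G\cV\prec\cH_0\qquad\text{and}\qquad\kappa(\Ind_P^G\cV,\eta)=0.
\]
Critical representations exist. We shall find one on which $N$ acts trivially.

Let $0<t_1<\dots<t_k$ be the eigenvalues of $\ad Z$ on $\nf$, with eigenspaces
$\nf_j$. Let $N_j=\exp(\nf_j\oplus\dots\oplus\nf_k)$ and $N_{k+1}=\{e\}$. These
groups are normal in $P$, and $N_j/N_{j+1}\cong\nf_j$ is central in $N/N_{j+1}$.
By descending induction it is enough to prove the following lemma.

\begin{lem}\label{lem-step}
If there is a critical representation which is trivial on $N_{j+1}$, then there
is one which is trivial on $N_j$.
\end{lem}

\subsection{Homogeneous functions on the strata}
Put $U=\nf_j^*$. The group $P$ acts on $U$ through $L$. The element $Z$ is
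central in $\lf$ and acts on $U$ by the scalar $-t_j$. So every $L$-orbit has $0$
in its closure.

For $0\ne\beta\in\lf\cap\pf$ we use the following notation. Let
$Q_\beta\subset L$ be the parabolic subgroup defined by the eigenvalues $\ge0$ of
$\ad\beta$. Write the centralizer of $\beta$ in $L$ as
$L^1_\beta\times\exp(\R\beta)$, where the Lie algebra of $L_\beta^1$ is
orthogonal to $\beta$. Let $U_\beta$ be the sum of the eigenspaces of $\beta$ on
$U$ with eigenvalues $\ge\|\beta\|^2$. Let $p_\beta$ be the projection to the
eigenspace with eigenvalue $\|\beta\|^2$. Put
\[
\nu(\xi)=\log\inf_{l\in L_\beta^1}\|l\,p_\beta\xi\|,\qquad
U_\beta^{ss}=\{\xi\in U_\beta\colon\nu(\xi)>-\infty\}.
\]
The set $U_\beta^{ss}$ is stable under $Q_\beta$.

We use the real form of the stratification theorem of Kirwan and Ness
\cite{HSS}, \cite[Theorem 1.3 and \S\S7, 8]{BL}. (The action in \cite{BL} is
faithful. This is arranged by adding a faithful representation of $L$ to $U$.)
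It states that $U\setminus\{0\}$ is a disjoint union of $L$-invariant sets
$S_1,\dots,S_r$ with the following properties.
\begin{enumerate}
\item[(S1)] The sets $F_i=\{0\}\cup S_i\cup\dots\cup S_r$ are closed.
\item[(S2)] For each $i$ there is $\beta\neq0$ such that the action map
$L\times_{Q_\beta}U_\beta^{ss}\to S_i$ is a homeomorphism.
\end{enumerate}
Fix a non-empty stratum $S_i$ and the corresponding $\beta$. Let $P'=Q_\beta N$.
Then $P'=P_{Z+s\beta}$ for all small $s>0$.

\begin{lem}\label{lem-nu}
\begin{enumerate}
\item $\nu(p\xi)=\nu(\xi)+\langle\beta,H_{P'}(p\cdot o)\rangle$ for $p\in P'$ and
$\xi\in U^{ss}_\beta$.
\item $\nu$ is a locally bounded Borel function on $U_\beta^{ss}$.
\item $\langle Z,\beta\rangle=-t_j<0$.
\end{enumerate}
\end{lem}
\begin{proof}
The unipotent radical of $P'$ does not change $p_\beta\xi$, the group
$L^1_\beta$ does not change $\nu$, and $\exp(t\beta)$ multiplies $p_\beta\xi$ by
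$e^{t\|\beta\|^2}$. This gives (1).

The function $\nu$ is upper semicontinuous. For (2) it remains to exclude
$\xi_n\to\xi\in U_\beta^{ss}$ with $\nu(\xi_n)\to-\infty$. In that case the
Cartan decomposition of $L_\beta^1$ gives $a_nk_np_\beta\xi_n\to0$, with $a_n$
in a fixed split torus and $k_n\in K\cap L_\beta^1$. We may assume that
$k_n\to k$. Every character of the torus which occurs in $kp_\beta\xi$ must tend
to $0$ on $a_n$. Hence $a_nkp_\beta\xi\to0$, contrary to $\xi\in U_\beta^{ss}$.

Finally, $Z-\langle Z,\beta\rangle\|\beta\|^{-2}\beta$ lies in the Lie algebra of
$L_\beta^1$. It acts on the image of $p_\beta$ by the scalar
$-t_j-\langle Z,\beta\rangle$. Since $U_\beta^{ss}$ is not empty, this scalar is
zero.
\end{proof}

Let $Y=G\times_PU$. For an $L$-invariant set $S\subset U$ put $Y_S=G\times_PS$.
By (S2),
\[
Y_{S_i}\cong G\times_{P'}U_\beta^{ss}\cong K\times_{K\cap P'}U_\beta^{ss}.
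\]
Define a $K$-invariant function $u$ on $Y_{S_i}$ by $u([k,\xi])=\nu(\xi)$. By
Lemma \ref{lem-nu}, $u$ is well defined and locally bounded, and for $y=[e,\xi]$
we have
\[
u(g^{-1}y)=\nu(\xi)-\langle\beta,H_{P'}(g\cdot o)\rangle,\qquad g\in G.
\]
Thus $u$ is tame, $\|du\|_\infty=\|\beta\|$, and $(\eta-s\,du)(y)=Z+s\beta$.

So for small $s>0$, the weight $\eta-s\,du$ is the pullback of the tautological
weight under $Y_{S_i}\to G/P'=G\cdot b_{Z+s\beta}$. Moreover
$\|Z+s\beta\|<\|Z\|$ by Lemma \ref{lem-nu} (3). By the minimality of $Z$, there is
$s_0>0$ such that
\begin{equation}\label{shifted}
\kappa(\cH,\eta-s\,du)>0,\qquad0<s\le s_0,
\end{equation}
for every covariant representation $\cH\prec\cH_0$ over $Y_{S_i}$.

\subsection{Proof of Lemma \ref{lem-step}}
Let $\cV$ be critical and trivial on $N_{j+1}$. The spectral decomposition of
$N_j/N_{j+1}$ gives a $P$-equivariant projection valued measure on $U$, for which
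\begin{equation}\label{snag}
\cV(\exp\zeta)=e^{i\langle\,\cdot\,,\zeta\rangle}\quad(\zeta\in\nf_j),\qquad
\cV(n)=1\quad(n\in N_{j+1}).
\end{equation}
It makes $\cH=\Ind_P^G\cV$ a covariant representation over $Y$.

By Green's imprimitivity theorem \cite[Chapter 4]{Wil}, induction is an
equivalence between the representations of $C_0(U)\rtimes P$ and those of
$C_0(Y)\rtimes G$, and it respects weak containment. The identities \eqref{snag}
say that certain multipliers of $C_0(U)\rtimes P$ act by zero. So they pass to
weakly contained representations.

Put $F_{r+1}=\{0\}$. Among the critical representations which are trivial on
$N_{j+1}$, choose $\cV$ with spectrum in $F_i$ for the largest possible $i$. We
have to show that $i=r+1$. Suppose that $i\le r$. The summand of $\cV$ which
belongs to $F_{i+1}$ is not critical. Hence the summand which belongs to $S_i$ is
critical, and we replace $\cV$ by it. Now $\cH$ is a covariant representation
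over $Y_{S_i}$.

We claim that there are $T,c>0$ such that
\begin{equation}\label{ends}
\|D_\eta\omega\|\ge c\|\omega\|\qquad
\text{if $\omega\in W^q$ is supported in $\{|u|\ge T\}$.}
\end{equation}
If not, there are unit vectors $\omega_n$ supported in $\{|u|\ge n\}$ with
$D_\eta\omega_n\to0$.

We first check that the measures $m_{\omega_n}$ on $Y=K\times_{K\cap L}U$ are
tight. Regard $\omega\in W^q$ as a function on $G$ with values in
$\cV\otimes\Lambda^q\pf^*\otimes E$. Let $\zeta_a$ be an orthonormal basis of
$\gf$ containing a basis of $\nf_j$. By $K$-equivariance, $\|\omega(k)\|$ and
$\sum_a\|(\pi(\zeta_a)\omega)(k)\|^2$ are independent of $k\in K$. Therefore
\[
\int_Y\|\xi\|^2\,dm_\omega=\sum_{\zeta_a\in\nf_j}\|\cV(\zeta_a)\omega(e)\|^2
\le\sum_a\|\pi(\zeta_a)\omega\|^2.
\]
By \eqref{garding} this is bounded for $\omega=\omega_n$.

So we may assume that $m_{\omega_n}$ converges to a probability measure $m$ on
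$Y_{F_i}$. The set $Y_{S_i}$ is open in $Y_{F_i}$, and $u$ is locally bounded on
it. Hence $m(Y_{S_i})=0$, and $m$ is concentrated on $Y_{F_{i+1}}$. Lemma
\ref{lem-lim} and the remark on \eqref{snag} now give a critical representation,
trivial on $N_{j+1}$, with spectrum in $F_{i+1}$. This contradicts the choice of
$i$ and proves \eqref{ends}.

Choose $0<s\le s_0$ with $s\|\beta\|\le c/2$. By \eqref{shifted},
\[
c_1=\min\{c/2,\ \kappa(\cH,\eta-s\,du)\}>0.
\]
Let $R=4\|\beta\|/c_1$. Choose a smooth function $\psi$ on $\R$ such that $\psi'$
has compact support, $0\le\psi'\le s$, and $\psi'=s$ on $[-T-2R,T+2R]$. Put
$\eta_1=\eta-d(\psi\circ u)$.

Each set $\{|u-t|\le R\}$ is contained in $\{|u|\le T+2R\}$ or in $\{|u|\ge T\}$.
In the first case $\eta_1=\eta-s\,du$ on this set. In the second case we use
\eqref{ends} and $\|\eta_1-\eta\|_\infty\le c/2$. In both cases
$\|D_{\eta_1}\omega\|\ge c_1\|\omega\|$ for all $\omega\in W^q$ supported in the
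set. Lemma \ref{lem-ims} gives $\kappa(\cH,\eta_1)\ge c_1/2$. Since $\psi$ is
bounded, Lemma \ref{lem-bdd} gives $\kappa(\cH,\eta)>0$. But $\cV$ is critical.
This contradiction proves the lemma. \qed

\subsection{End of the proof of Proposition \ref{prop-model}}
We now have a critical representation $\cV$ which factors through $L$. By Lemma
\ref{lem-lim}, applied over $G/P$, we may assume that there is a non-zero
$\omega\in W^q$ with $D_\eta\omega=0$.

Decompose $\cV$ as a direct integral of irreducible representations $\sigma$ of
$L$. Then $\Ind_P^G\cV$, $D_\eta$ and $\omega$ decompose accordingly, and
$\Ind_P^G\sigma\prec\cH_0$ for almost all $\sigma$. Choose such a $\sigma$ for
which the component $\omega_\sigma$ is non-zero and is killed by $D_\eta$. Since
$\Ind_P^G\sigma$ is admissible, $\omega_\sigma$ is smooth. It is $d_\eta$-closed
and orthogonal to the image of $d_\eta$.

Realize $\Ind_P^G\sigma$ by functions on $G$ which are equivariant under left
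translation by $P$. Put $\lambda=\langle Z,\cdot\rangle\in\af^*$. This is positive
because $P=P_Z$. Multiplication by $e^{b_Z(g\cdot o)}$ identifies the complex
$(C^*,d_\eta)$ with the $(\gf,K)$-complex of $I(P,\sigma,\lambda)\otimes E$. So
$(P,\sigma,\lambda)$ is a datum of degree $q$. \qed

\section{Weighted estimates on $\Gamma\bs X$}\label{sec-lattice}

Let $\Gamma$ be a lattice, $V$ a unitary representation of $\Gamma$, and
$\cH_0=\Ind_\Gamma^GV$. This is a covariant representation over $\Gamma\bs G$. By
a \emph{form} we mean a $\Gamma$-equivariant differential form on $X$ with values
in $V\otimes E$. Then $C^q$ is the space of $q$-forms which are square integrable
over $\Gamma\bs X$, and $d$ is the exterior derivative.

The cohomology $H^*(\Gamma,V\otimes E)$ is computed by the smooth forms. It is
also computed by the forms $\beta$ for which $\beta$ and $d\beta$ are locally
square integrable. Let $h$ be the function of Proposition \ref{prop-h}.

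\begin{prop}\label{prop-est}
Suppose that $\cH_0$ has no datum of degree $q$. Then there is $c_2>0$ with the
following property. Given $T'\in\R$ and a continuous function $f$ on
$\Gamma\bs X$, there is a smooth $\Gamma$-invariant function $\varphi\ge0$ such
that $\varphi=0$ on $\{h\le T'\}$, $\varphi\ge f$ outside a compact set, and
\begin{equation}\label{est}
\|D_{d\varphi}\omega\|\ge c_2\|\omega\|
\end{equation}
for all smooth $q$-forms $\omega$ with compact support modulo $\Gamma$.
\end{prop}
\begin{proof}
We take $\varphi=\psi\circ h$. By Proposition \ref{prop-h}, $|dh|\ge1/2$ on
$\{h\ge T_0\}$ for some $T_0$.

The operators $\ve_i+\iota_i$ anticommute with the $\ve_j-\iota_j$. So the
anticommutator of $D$ with $D_{d\varphi}-D$ has order zero. It is bounded
pointwise by $C(|\psi'(h)|+|\psi''(h)|)$. For $\omega$ supported in $\{h\ge T_0\}$
we get
\[
\|D_{d\varphi}\omega\|^2\ge\int_{\Gamma\bs X}
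\left(\tfrac14\psi'(h)^2-C|\psi'(h)|-C|\psi''(h)|\right)|\omega|^2.
\]
Choose $s_*\ge1$ with $s^2/8-Cs\ge1$ for all $s\ge s_*$. If
$|\psi''|\le(1+\psi'^2)/(16C)$, it follows that
\begin{equation}\label{large}
\|D_{d\varphi}\omega\|\ge\|\omega\|\qquad
\text{if $\omega$ is supported in $\{h\ge T_0,\ \psi'(h)\ge s_*\}$.}
\end{equation}

Next we show that there are $T\ge T_0$ and $0<c\le1$ such that
\begin{equation}\label{medium}
\|D_{s\,dh}\omega\|\ge c\|\omega\|\qquad
\text{if $0\le s\le s_*$ and $\omega$ is supported in $\{h\ge T\}$.}
\end{equation}
Otherwise there are $s_n\to s$ and unit vectors $\omega_n$, supported in
$\{h\ge n\}$, with $D_{s_ndh}\omega_n\to0$. Then also $D_{s\,dh}\omega_n\to0$.

Consider the equivariant map $\Gamma\bs G\to\cF$ which sends $\Gamma g$ to
$x\mapsto s\,h(gx)$. Its image has compact closure, and it pulls the tautological
weight back to $s\,dh$. By Proposition \ref{prop-h} (2), every weak limit of the
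images of the $m_{\omega_n}$ is concentrated on $\cB$. So Lemma \ref{lem-lim} and
Proposition \ref{prop-model} produce a datum of degree $q$. This is a
contradiction, and \eqref{medium} follows.

Proposition \ref{prop-model}, applied over the point $b_0$, also gives
$\kappa(\cH_0,0)>0$. We may assume that $c\le\kappa(\cH_0,0)$.

Choose $R>0$ with $2\|dh\|_\infty/R\le c/4$. Choose $0<\epsilon\le1/(16C)$ so small
that $\arctan s_*+2R\epsilon<\pi/2$ and
\[
\left(\tan(\arctan s+2R\epsilon)-s\right)\|dh\|_\infty\le c/2,\qquad0\le s\le s_*.
\]
Let $\vartheta\colon\R\to[0,\pi/2)$ be smooth, with $0\le\vartheta'\le\epsilon$, and
with $\vartheta(t)=0$ for $t\le\max\{T+2R,T'\}$. Put
$\psi(t)=\int_{-\infty}^t\tan\vartheta$. Then $0\le\psi''\le\epsilon(1+\psi'^2)$. We
can let $\vartheta$ tend to $\pi/2$ as fast as we like. Since $h$ is proper, we can
thus arrange that $\varphi\ge f$ outside a compact set.

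Let $\omega$ be supported in $\{|h-t|\le R\}$ and put $s=\psi'(t-R)$. There are
three cases.
\begin{itemize}
\item If $t-R\le T$, then $d\varphi=0$ on the support, and we use
$c\le\kappa(\cH_0,0)$.
\item If $t-R>T$ and $s\ge s_*$, we use \eqref{large}.
\item If $t-R>T$ and $s<s_*$, then $|d\varphi-s\,dh|\le c/2$ on the support, and
we use \eqref{medium}.
\end{itemize}
In each case $\|D_{d\varphi}\omega\|\ge(c/2)\|\omega\|$. For compactly supported
forms, the proof of Lemma \ref{lem-ims} does not need the weight to be bounded. It
gives \eqref{est} with $c_2=c/4$.
\end{proof}

Consider the maximal closed extension of $d_{d\varphi}=e^{-\varphi}de^\varphi$ on
square integrable forms. Since $\Gamma\bs X$ is complete, the compactly supported
smooth forms are dense, in the graph norm, in the intersection of its domain with
the domain of its adjoint. The usual proof, by cutoff functions with small
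gradient and Friedrichs mollifiers, applies to forms with values in a Hilbert
space. Hence \eqref{est} holds on this intersection.

\begin{proof}[Proof of Theorem \ref{th-main}]
Suppose that there is no datum of degree $q$. Let $\alpha$ be a smooth closed
$q$-form. Choose $\varphi$ as in Proposition \ref{prop-est} such that
$e^{-\varphi}\alpha$ is square integrable. By \eqref{est} and \cite[\S1.1]{Ho}, there
is a square integrable $\beta$ with $d_{d\varphi}\beta=e^{-\varphi}\alpha$. Then
$\alpha=d(e^\varphi\beta)$. So $H^q(\Gamma,V\otimes E)=0$.
\end{proof}

The same estimate gives information in the next degree.

\begin{prop}\label{prop-inj}
Suppose that $\cH_0$ has no datum of degree $q$. Then a non-zero square integrable
harmonic $(q+1)$-form $\omega$ has non-zero class in $H^{q+1}(\Gamma,V\otimes E)$.
\end{prop}
\begin{proof}
Suppose that $\omega=d\beta$ with $\beta$ smooth. Choose $\varphi_n$ as in
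Proposition \ref{prop-est}, with $\varphi_n=0$ on $\{h\le n\}$ and
$e^{-\varphi_n}\beta$ square integrable. Let $\beta_n$ be the projection of
$e^{-\varphi_n}\beta$ to the orthogonal complement of the kernel of
$d_{d\varphi_n}$. Then $d_{d\varphi_n}\beta_n=e^{-\varphi_n}\omega$, and \eqref{est}
gives $\|\beta_n\|\le\|\omega\|/c_2$.

A weak limit $\beta_\infty$ of the $\beta_n$ is square integrable and satisfies
$d\beta_\infty=\omega$. By completeness,
$\|\omega\|^2=\langle\beta_\infty,d^*\omega\rangle=0$.
\end{proof}

\section{Vanishing below the Borel--Wallach range}\label{sec-van}

It remains to bound the degree of a datum. Inequalities of the following type also
underlie \cite{Sa} and \cite{LSc}. We include the short argument.

\begin{lem}\label{lem-deg}
Let $(P,\sigma,\lambda)$ be a datum of degree $q$ for $\cH_0$. If $\cH_0$ is
tempered, or if the highest weight $\mu$ of $E$ is regular, then $q\ge q_0(G)$.
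\end{lem}
\begin{proof}
Let $\hf=\tf\oplus\af_1$ be a $\theta$-stable Cartan subalgebra of $\lf$, with $\tf$
maximal abelian in $\kf\cap\lf$. Then $\delta(M)=\dim\af_1-\dim\af$. As positive
roots take those in $\nf$, together with a $\theta$-stable positive system for
$\lf$. Let $\rho$ be their half sum.

By Kostant's theorem \cite{Ko}, $H^*(\nf,E)$ is a sum of irreducible $\lf$-modules
$E_w$, with highest weight $w(\mu+\rho)-\rho$, occurring in degree $\ell(w)$. By
\cite[III.3.3]{BW} there are $w$ and $j$ such that, with $\Lambda=w(\mu+\rho)$,
\[
\Lambda|_\af=-\lambda,\qquad H^j(\mf,K\cap M;\sigma\otimes E_w)\ne0,\qquad
q\ge\ell(w)+j.
\]

We first show that $j\ge q_0(M)$. If $\mu$ is regular, then so is the highest weight
of $E_w$. The $\theta$-stable parabolic subalgebra attached to $\sigma$ in
\cite[\S5]{VZ} is then a Borel subalgebra, and the cohomology starts in degree
$q_0(M)$.

If $\cH_0$ is tempered, then so is $\Ind_P^G\sigma$. This implies that $\sigma$ is
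tempered. Indeed, temperedness means that the real parts of the normalized exponents
along a minimal parabolic subgroup are non-negative combinations of positive roots
\cite[Chapter 5]{Wa}. Evaluation at $e$ shows that the exponents of $\sigma$ are among
those of $\Ind_P^G\sigma$. Their real parts vanish on $\af$, so only roots of $L$
occur in the combinations. For tempered $\sigma$ we have $j\ge q_0(M)$ by
\cite[III.5]{BW}.

Next we estimate $\ell(w)$. Since $\sigma$ is unitary, the restriction of $E_w$ to
$\mf$ is invariant under $\theta$ \cite[II.6.12]{BW}. Hence
$\Lambda-\theta\Lambda=-2\lambda$. The involution $\alpha\mapsto-\theta\alpha$ permutes
the roots of $\hf$ in $\nf$, and
\[
\langle\Lambda,\alpha\rangle+\langle\Lambda,-\theta\alpha\rangle
=-2\langle\lambda,\alpha\rangle<0.
\]
Now $\ell(w)$ is the number of roots $\alpha$ in $\nf$ with
$\langle\Lambda,\alpha\rangle<0$. Thus $2\ell(w)\ge\dim\nf+m$, where $m$ is the number
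of real roots in $\nf$.

There are no real roots in $\lf$. So the common kernel of these $m$ roots on $\af_1$
is central in the centralizer of $\tf$ in $\gf$. In particular, it commutes with a
maximal abelian subalgebra of $\kf$ containing $\tf$. Hence
$\delta(G)\ge\dim\af_1-m$. Let $X_M$ be the symmetric space of $M$. Using
$\dim X=\dim X_M+\dim\af+\dim\nf$, we obtain
\[
2q\ge\dim\nf+m+\dim X_M-\delta(M)=\dim X-(\dim\af_1-m)\ge2q_0(G).\qedhere
\]
\end{proof}

Theorem \ref{th-van} follows from Theorem \ref{th-main} and Lemma \ref{lem-deg}. For
the sharpness of the bound we need one more lemma.

\begin{lem}\label{lem-bottom}
Suppose that $\tau\cong\tau\circ\theta$. Then there is an irreducible tempered
representation $\pi$ of $G$ and a $G$-equivariant closed $q_0(G)$-form on $X$ with
values in $\pi\otimes E$ whose class in $H^{q_0(G)}(\Gamma,\pi\otimes E)$ is non-zero
for every lattice $\Gamma$.
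\end{lem}
\begin{proof}
There is a fundamental series representation $\pi$ with
$H^{q_0(G)}(\gf,K;\pi\otimes E)\ne0$ (see \cite[III.5]{BW}, \cite[\S5]{VZ}). A non-zero
class is represented by a $G$-equivariant harmonic form on $X$. This form has constant
pointwise norm, so it is square integrable over $\Gamma\bs X$. The representation
$\Ind_\Gamma^G(\pi|_\Gamma)\cong\pi\otimes L^2(\Gamma\bs G)$ is tempered. By Lemma
\ref{lem-deg} it has no datum of degree $q_0(G)-1$. Now apply Proposition
\ref{prop-inj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-l2}]
The representations of the reduced $C^*$-algebra are the unitary representations
$V\prec\ell^2(\Gamma)$. For these, $\Ind_\Gamma^GV\prec L^2(G)$. So the first assertion
follows from Theorem \ref{th-van} and Lemma \ref{lem-cstar}. The restriction to
$\Gamma$ of a tempered representation of $G$ is weakly contained in $\ell^2(\Gamma)$.
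So the second assertion follows from Lemmas \ref{lem-bottom} and \ref{lem-cstar}.
\end{proof}

\section{The case $G=\SL(n,\R)$}\label{sec-sln}

Here $q_0(G)=\lfloor n^2/4\rfloor$. Let $\Gamma$ be as in Theorem \ref{th-sln}. Its
cohomological dimension is $n(n-1)/2$ \cite{BoS}. By Theorem \ref{th-l2} and Lemma
\ref{lem-cstar}, $\Delta_q^{(2)}(\Gamma)$ is invertible outside the stated range.

For each $q$ in the range we have to find $V\prec\ell^2(\Gamma)$ with
$H^q(\Gamma,V)\ne0$. We adapt Harder's construction of Eisenstein classes \cite{Ha}.
The translates of a form are kept as the coordinates of a vector, so they only need to
be square summable. We may assume that $\Gamma$ is contained in the principal
congruence subgroup of level $3$.

Call an ordered partition $(I_1,\dots,I_k)$ of $\{1,\dots,n\}$ \emph{admissible} if
each $I_i$ is symmetric about its mean $c_i$, and $c_1<\dots<c_k$. Put $n_i=|I_i|$ and
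\[
\ell=\#\{(x,y)\colon x\in I_i,\ y\in I_j,\ i<j,\ x<y\}.
\]
The \emph{degree} of the partition is $\ell+\sum_i\lfloor n_i^2/4\rfloor$.

\begin{lem}\label{lem-eis}
If $q$ is the degree of an admissible partition, then $H^q(\Gamma,V)\ne0$ for some
$V\prec\ell^2(\Gamma)$.
\end{lem}
\begin{proof}
Let $P$ be the standard parabolic subgroup of type $(n_1,\dots,n_k)$. Put
$\Gamma_P=\Gamma\cap P$ and $\Gamma_N=\Gamma\cap N$. Then $\Gamma_P\subset NM^0$, and
$\Gamma_M=\Gamma_P/\Gamma_N$ is a lattice in $M^0=\prod_i\SL(n_i,\R)$.

Define $w$ by the rule that $w\rho$ lists the elements of $I_1,\dots,I_k$, each block
in decreasing order, diminished by $(n+1)/2$. Then $\ell(w)=\ell$. Realize the Kostant
module $E_w\subset H^\ell(\nf,\C)$ by harmonic elements of $\Lambda^\ell\nf_\C^*$. The
symmetry of the blocks means that the restriction of $E_w$ to $M^0$ is invariant under
$\theta$. The group $A$ acts on $E_w$ by $e^{-(\rho_P+\lambda)}$, where
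$\lambda=-w\rho|_\af$. This $\lambda$ is positive because $c_1<\dots<c_k$.

Apply Lemma \ref{lem-bottom} to $M^0$ and $E_w$. We get a tempered representation
$\pi$ of $M^0$ and an equivariant closed form $\omega_M$ on $X_M$ with values in
$\pi\otimes E_w$. It has degree $q-\ell$, and its class for $\Gamma_M$ is non-zero. (If
$M^0$ is trivial, $\omega_M$ is a non-zero vector of $E_w$.)

Regard the elements of $E_w$ as closed left invariant forms on $N$. Then $\omega_M$
defines a closed $\pi$-valued $q$-form $\omega$ on $X=N\times A\times X_M$. It is
equivariant under $NM^0$ and homogeneous under $A$. Hence the pointwise norms of
$\omega$ and of its covariant derivatives are constant multiples of
$e^{(\rho_P+\lambda)(H_P(x))}$.

The form $\omega$ has no $\Gamma_P$-equivariant primitive. Indeed, given one, restrict
it to $N\times X_M$, and average its coefficients in a left invariant coframe of $N$
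over $\Gamma_N\bs N$. Then apply the $M^0$-equivariant projection
$\Lambda^*\nf_\C^*\to E_w$ of Kostant's decomposition, which kills the exact elements.
The result would be a $\Gamma_M$-equivariant primitive of $\omega_M$.

Let $V$ be the representation of $\Gamma$ unitarily induced from the representation
$\pi$ of $\Gamma_P$. Since $\pi$ is tempered and $\Gamma_N$ is amenable, we have
$\pi\prec\ell^2(\Gamma_P/\Gamma_N)\prec\ell^2(\Gamma_P)$. Hence $V\prec\ell^2(\Gamma)$.
By Godement's criterion, the series
\[
\sum_{\gamma\in\Gamma_P\bs\Gamma}e^{2(\rho_P+\lambda)(H_P(\gamma x))}
\]
converges locally uniformly for positive $\lambda$. So $\gamma\mapsto\gamma^*\omega$
defines a smooth, closed, $\Gamma$-equivariant $q$-form with values in $V$. If it had an
equivariant primitive, evaluation at $\gamma=e$ would give a $\Gamma_P$-equivariant
primitive of $\omega$. Thus its class is non-zero.
\end{proof}

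\begin{lem}\label{lem-comb}
Every integer $q$ with $\lfloor n^2/4\rfloor\le q\le n(n-1)/2$ is the degree of an
admissible partition of $\{1,\dots,n\}$.
\end{lem}
\begin{proof}
We use induction on $n$, starting with $n=1$. The partition with one block has degree
$\lfloor n^2/4\rfloor$. For $1\le a\le\lfloor n/2\rfloor-1$ take
\begin{gather*}
I_1=\{1,n-a\},\qquad I_2=\{a+2,\dots,n-a-1\},\\
I_3=\{2,\dots,a+1\}\cup\{n-a+1,\dots,n\},
\end{gather*}
omitting $I_2$ if it is empty. The means are $(n+1-a)/2$, $(n+1)/2$ and $(n+2)/2$, and
the partition is admissible. With $m=n-2a-2$, its degree is
\[
(m+3a+ma)+\left(1+\lfloor m^2/4\rfloor+a^2\right)=\lfloor n^2/4\rfloor+a.
\]

Finally, appending the block $\{n\}$ to an admissible partition of $\{1,\dots,n-1\}$
gives an admissible partition and raises the degree by $n-1$. By induction this yields
all degrees from
\[
\lfloor(n-1)^2/4\rfloor+n-1=\lfloor n^2/4\rfloor+\lceil n/2\rceil-1
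\]
to $n(n-1)/2$. Together these cover the whole range.
\end{proof}

Theorem \ref{th-sln} follows from Lemmas \ref{lem-eis}, \ref{lem-comb} and
\ref{lem-cstar}.

\begin{thebibliography}{HSS}

\bibitem[BS]{BS} U. Bader, R. Sauer, \emph{Higher Kazhdan property and unitary
cohomology of arithmetic groups}, arXiv:2308.06517.

\bibitem[BL]{BL} C. B\"ohm, R. A. Lafuente, \emph{Real geometric invariant theory},
arXiv:1701.00643.

\bibitem[Bo1]{Bo1} A. Borel, \emph{Introduction aux groupes arithm\'etiques},
Hermann, Paris, 1969.

\bibitem[Bo2]{Bo2} A. Borel, \emph{The $L^2$-cohomology of negatively curved
Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10}
(1985).

\bibitem[BoS]{BoS} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups},
Comment. Math. Helv. \textbf{48} (1973).

\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete
subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc.,
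2000.

\bibitem[CG]{CG} J. Cheeger, M. Gromov, \emph{Bounds on the von Neumann dimension of
$L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential
Geom. \textbf{21} (1985).

\bibitem[Fr]{Fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann.
Sci. \'Ecole Norm. Sup. \textbf{31} (1998).

\bibitem[Ga]{Ga} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence
et de groupes}, Publ. Math. IH\'ES \textbf{95} (2002).

\bibitem[GR]{GR} H. Garland, M. S. Raghunathan, \emph{Fundamental domains for
lattices in ($\R$-)rank 1 semisimple Lie groups}, Ann. of Math. \textbf{92} (1970).

\bibitem[Ha]{Ha} G. Harder, \emph{On the cohomology of discrete arithmetically
defined groups}, in: Discrete subgroups of Lie groups and applications to moduli,
Oxford Univ. Press, 1975.

\bibitem[HSS]{HSS} P. Heinzner, G. W. Schwarz, H. St\"otzel, \emph{Stratifications
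with respect to actions of real reductive groups}, Compos. Math. \textbf{144} (2008).

\bibitem[Ho]{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the
$\bar\partial$ operator}, Acta Math. \textbf{113} (1965).

\bibitem[Ka]{Ka} H. Kammeyer, \emph{$L^2$-invariants of nonuniform lattices in
semisimple Lie groups}, Algebr. Geom. Topol. \textbf{14} (2014).

\bibitem[Ko]{Ko} B. Kostant, \emph{Lie algebra cohomology and the generalized
Borel--Weil theorem}, Ann. of Math. \textbf{74} (1961).

\bibitem[LSc]{LSc} J.-S. Li, J. Schwermer, \emph{On the Eisenstein cohomology of
arithmetic groups}, Duke Math. J. \textbf{123} (2004).

\bibitem[LSu]{LSu} J.-S. Li, B. Sun, \emph{Low degree cohomologies of congruence
groups}, arXiv:1901.00719.

\bibitem[LM]{LM} N. Lohou\'e, S. Mehdi, \emph{The Novikov--Shubin invariants for
locally symmetric spaces}, J. Math. Pures Appl. \textbf{79} (2000).

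\bibitem[Lo]{Lo} J. Lott, \emph{The zero-in-the-spectrum question}, Enseign. Math.
\textbf{42} (1996).

\bibitem[LL]{LL} J. Lott, W. L\"uck, \emph{$L^2$-topological invariants of
3-manifolds}, Invent. Math. \textbf{120} (1995).

\bibitem[Lu]{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to
geometry and $K$-theory}, Springer, 2002.

\bibitem[LuS]{LuS} W. L\"uck, T. Schick, \emph{$L^2$-torsion of hyperbolic manifolds
of finite volume}, Geom. Funct. Anal. \textbf{9} (1999).

\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups},
Springer, 1991.

\bibitem[NS]{NS} E. Nelson, W. F. Stinespring, \emph{Representation of elliptic
operators in an enveloping algebra}, Amer. J. Math. \textbf{81} (1959).

\bibitem[Ol]{Ol} M. Olbrich, \emph{$L^2$-invariants of locally symmetric spaces},
Doc. Math. \textbf{7} (2002).

\bibitem[Sa]{Sa} L. Saper, \emph{$\mathcal L$-modules and the conjecture of Rapoport
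and Goresky--MacPherson}, Ast\'erisque \textbf{298} (2005).

\bibitem[Sh]{Sh} Y. Shalom, \emph{Rigidity of commensurators and irreducible
lattices}, Invent. Math. \textbf{141} (2000).

\bibitem[Si]{Si} B. Simon, \emph{Semiclassical analysis of low lying eigenvalues. I},
Ann. Inst. H. Poincar\'e Sect. A \textbf{38} (1983).

\bibitem[VZ]{VZ} D. Vogan, G. Zuckerman, \emph{Unitary representations with non-zero
cohomology}, Compositio Math. \textbf{53} (1984).

\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups I}, Academic Press, 1988.

\bibitem[Wil]{Wil} D. P. Williams, \emph{Crossed products of $C^*$-algebras}, Amer.
Math. Soc., 2007.

\bibitem[Wit]{Wit} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential
Geom. \textbf{17} (1982).

\end{thebibliography}

\end{document}
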